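\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}

\makeatletter \@addtoreset{equation}{section} \makeatother

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ent}{\mathrm{ent}}
\newcommand{\dv}{\mathrm{div}\,}

\begin{document}

\title{Fluctuations of logarithmic gases in arbitrary dimension\\ and minimal energy on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $n$ particles with logarithmic repulsion on a closed manifold of any dimension $d\ge2$, at any
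inverse temperature $\beta>0$, and assume that the equilibrium density is smooth and positive. We prove the
central limit theorem for smooth linear statistics, with explicit mean and variance, and we expand the free
energy up to $o(n)$. The new range is $d\ge3$, where the interaction has longer range than the Coulomb one.
As an application, the next-order constant in the minimal logarithmic and Riesz energy on the sphere
$\Sp^d$ is shown to exist for all $0\le s<d$. For $d=8,24$ it has the value conjectured by Brauchart, Hardin
and Saff.
\end{abstract}

\section{Introduction and main results}\label{s:1}

Let $M\subset\R^D$ be a submanifold of dimension $d$ with Riemannian volume $dx$. The logarithmic gas on
$M$ is the system of $n$ particles with the joint density
\begin{equation}\label{p}
p_{n,\beta}(x_1,\dots,x_n)=Q_{n,\beta}^{-1}\prod_{i=1}^n e^{-n\beta V(x_i)/2}\prod_{1\le i<j\le n}|x_i-x_j|^\beta .
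\end{equation}
Here $\beta>0$, $V:M\to\R$ is a potential, $|\cdot|$ is the Euclidean norm, and $Q_{n,\beta}$ is the
partition function. We write $\E_\beta$ for the expectation and
\[
\mathcal N_n[f]=\sum_{i=1}^nf(x_i)
\]
for the linear statistic of a test function $f$. To leading order $\mathcal N_n[f]$ equals $n\int f\,d\mu$,
where the equilibrium measure $\mu$ attains the minimum
\begin{equation}\label{EV}
\mathcal E_V=\min_{\mu}\Big\{\iint\log\frac1{|x-y|}\,\mu(dx)\mu(dy)+\int V\,d\mu\Big\}
\end{equation}
over probability measures on $M$. The functional in (\ref{EV}) is quadratic. This suggests that in every
dimension the difference $\mathcal N_n[f]-n\int f\,d\mu$ is asymptotically Gaussian without any
normalization, and that the potential of the fluctuations tends to a log-correlated Gaussian field (see
\cite{DRSV} for these fields).

For $d=1$ the density (\ref{p}) describes eigenvalues of matrix models, and the central limit theorem goes
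back to Johansson \cite{Jo}. Kriecherbauer and Shcherbina \cite{KS} developed his method for real analytic
potentials with one-interval support. They perturb $V$ by $n^{-1}h$, start from a rough a priori bound,
improve it by the loop equation in all perturbed ensembles, and pass from perturbed expectations to
exponential moments and to $\log Q_{n,\beta}$ by integration in a parameter. Closed curves in the plane are
treated in \cite{CJ,JW}.

For $d=2$ the logarithm is the Coulomb kernel. The central limit theorem in the plane was proved for
$\beta=2$ in \cite{RV,AHM}, and for all $\beta$, also on mesoscopic scales, by Lebl\'e and Serfaty
\cite{LS18} and by Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY}. The new feature of this case is that
the quadratic term of the loop equation is no longer negligible. To evaluate it, one needs the free energy
up to $o(n)$.

For $d\ge3$ such an expansion has not been available. The known derivations for Riesz kernels $|x|^{-s}$,
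with $s=0$ standing for the logarithm, write the energy through an electric field and screen this field in
boxes \cite{PS17,LS17}. This requires $d-2\le s<d$, and so do the fluctuation results of \cite{Se23,PeS}.
The logarithm belongs to this range only if $d\le2$. For $s<d-2$ the boundary charges created by cutting a
configuration can carry more than the volume energy; see the review \cite{Lw} for the state of this regime.
Sharp bounds on the quadratic term are known for all $s$ \cite{HRS}, but they give its order and not its
limit. As far as we know, no central limit theorem at fixed $\beta$ has been proved for a logarithmic gas
with $d\ge3$.

In this paper we prove it in every dimension. We follow the scheme of \cite{Jo,KS}: a rough bound, the loop
equation in perturbed ensembles, and integration in the perturbation. The quadratic term is identified by
comparing a deformation of the gas with the free energy, an idea taken from \cite{LS18}. The main new step is
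a computation of the free energy which uses no screening. Its value is the minimum of energy plus entropy
over stationary point processes, as in \cite{LS17}, with the energy written through the two-point function,
as in \cite{Le}. The trial states consist of independent pieces whose mean densities add up exactly to the
background. This device comes from the theory of the uniform electron gas \cite{LLS,CP}. We cut the pieces
along spheres, which keeps the boundary charges small.

We work under the following conditions.

\medskip\noindent\textbf{Condition C1.} \textit{$M$ is a smooth compact connected submanifold of $\R^D$
without boundary, of dimension $d\ge2$.}

\medskip\noindent\textbf{Condition C2.} \textit{$V\in C^\infty(M)$, and $\mu=\rho\,dx$ with
$\rho\in C^\infty(M)$ and $\min_M\rho>0$.}

\begin{remark}
Put $Gu(x)=\int_M\log|x-y|^{-1}u(y)\,dy$. Under C2 the Euler--Lagrange equation reads
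\begin{equation}\label{EL}
2G\rho+V=\mathrm{const}\quad\hbox{on }M.
\end{equation}
Conversely, every smooth positive probability density is the equilibrium density of $V=-2G\rho$. The basic
example is the unit sphere $\Sp^d\subset\R^{d+1}$ with $V=0$.
\end{remark}

\begin{remark}
The operator $G$ is a self-adjoint elliptic pseudodifferential operator of order $-d$ (see
\cite[Ch.~7]{Ta}), and it is strictly positive on functions of mean zero. By the Fredholm alternative and
elliptic regularity, for every $f\in C^\infty(M)$ there is a unique $\cD f\in C^\infty(M)$ with
\begin{equation}\label{D}
G(\cD f)=f+\mathrm{const},\qquad \int_M\cD f\,dx=0 .
\end{equation}
\end{remark}

Our main result describes the fluctuations.

\begin{theorem}\label{t:1}
Assume C1--C2. For every $\beta>0$, every real $f\in C^\infty(M)$ and every $t\in\R$,
\begin{multline}\label{t1}
\lim_{n\to\infty}\log\E_\beta\Big\{\exp\Big[t\Big(\mathcal N_n[f]-n\int f\,d\mu\Big)\Big]\Big\}\\
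=t\Big(\frac1{2d}-\frac1\beta\Big)\int_M\cD f\,\log\rho\,dx+\frac{t^2}{2\beta}\int_Mf\,\cD f\,dx .
\end{multline}
In particular, $\mathcal N_n[f]-n\int f\,d\mu$ converges to a Gaussian random variable in distribution and
with all moments.
\end{theorem}

\begin{remark}
For $\Sp^d$ with $V=0$ the limiting mean is zero and the variance is
\[
\frac{2}{\beta\,(d-1)!}\sum_{\ell\ge1}\ell(\ell+1)\cdots(\ell+d-1)\,\|f_\ell\|^2 ,
\]
where $f_\ell$ is the component of $f$ in the spherical harmonics of degree $\ell$, and the norm is that of
$L^2$ of the uniform probability measure. In general, for $f=Gu$ with $\int u\,dx=0$ the variance is
$\beta^{-1}\int u\,Gu\,dx$, so the limiting potential is log-correlated. We obtain no rate of convergence,
and we do not treat mesoscopic test functions or equilibrium measures with a boundary.
\end{remark}

The second result concerns the partition function.

\begin{theorem}\label{t:2}
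There is a constant $c_d(\beta)$, depending only on $d$ and $\beta$, such that under C1--C2
\begin{equation}\label{t2}
\log Q_{n,\beta}=-\frac\beta2\,\mathcal E_V\,n^2+\frac{\beta}{2d}\,n\log n
+\Big(c_d(\beta)+\Big(\frac\beta{2d}-1\Big)\int_M\rho\log\rho\,dx\Big)n+o(n).
\end{equation}
\end{theorem}

The computation of the free energy also applies at zero temperature and to Riesz kernels. Put
\[
g_0(z)=-\log|z|,\qquad g_s(z)=|z|^{-s}\ \ (0<s<d),\qquad
E_{s,d}(n)=\min_{x_1,\dots,x_n\in\Sp^d}\sum_{i\ne j}g_s(x_i-x_j).
\]
Let $I_{s,d}$ be the $g_s$-energy of the uniform probability measure on $\Sp^d$, and let $|\Sp^d|$ be the
volume of the sphere. The order of $E_{s,d}(n)-I_{s,d}n^2$ is classical (see \cite{KuS,Br}). Brauchart,
Hardin and Saff \cite{BHS}, extending a conjecture of Kuijlaars and Saff \cite{KuS}, predicted the next
constant and expressed it in special dimensions through the Epstein function
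$\zeta_\Lambda(z)=\sum_{x\in\Lambda\setminus\{0\}}|x|^{-z}$, continued analytically. The existence of the
constant for $d=2$, $s=0$ is due to B\'etermin and Sandier \cite{BS}. For gases in $\R^d$ with
$d-2\le s<d$ the corresponding expansion was proved by Petrache and Serfaty \cite{PS17}, who also identified
its constant in dimensions $8$ and $24$ \cite{PS20}.

\begin{theorem}\label{t:3}
For every $d\ge2$ and $0\le s<d$ there is a constant $w_{s,d}$ such that
\begin{align*}
E_{0,d}(n)&=I_{0,d}\,n^2-\frac1d\,n\log n+\Big(w_{0,d}+\frac1d\log|\Sp^d|\Big)n+o(n),\\
E_{s,d}(n)&=I_{s,d}\,n^2+w_{s,d}\,|\Sp^d|^{-s/d}\,n^{1+s/d}+o(n^{1+s/d}),\qquad 0<s<d.
\end{align*}
If $d=8$ and $\Lambda$ is the $E_8$ lattice, or $d=24$ and $\Lambda$ is the Leech lattice, both of covolume
one, then $w_{0,d}=\zeta_\Lambda'(0)$ and $w_{s,d}=\zeta_\Lambda(s)$ for $0<s<d$.
\end{theorem}

The values predicted in \cite{BHS} for $d=2$ and $d=4$ are not determined here.

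Section \ref{s:2} derives Theorems \ref{t:1} and \ref{t:2} from a statement on the thermodynamic limit and
an a priori bound. Section \ref{s:3} gives the variational formula for the constants and proves Theorem
\ref{t:3}. The thermodynamic limit is established in Section \ref{s:4}, and the a priori bound in Section
\ref{s:5}.

\section{Proof of Theorems \ref{t:1}, \ref{t:2}}\label{s:2}

Constants $C$ do not depend on $n$ or on the configuration. We put
\[
a=n^{-1/d},\qquad X=\sum_{i=1}^n\delta_{x_i},\qquad \nu=X-n\mu,\qquad \nu(f)=\int f\,d\nu ,
\]
and define the energy at the scale $a$ of the interparticle distance by
\begin{equation}\label{W}
W=\iint_{x\ne y}g_s\Big(\frac{x-y}{a}\Big)\nu(dx)\nu(dy).
\end{equation}
If two particles coincide, we set $W=+\infty$. For a symmetric probability measure $Q$ on $M^n$ and
$T\ge0$ let
\[
\cF_n(Q)=\E_QW+T\,H(Q\,|\,\mu^{\otimes n}),
\]
where $H$ is the relative entropy. The second term is omitted when $T=0$. These quantities depend only on
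$(M,\mu)$ and the parameters $s,T$.

\begin{proposition}\label{p:1}
Let $M$ satisfy C1 and let $\mu=\rho\,dx$ be a probability measure with smooth positive density. Let
$T\ge0$, and assume that either $s=0$, or $0<s<d$ and $\rho\equiv1$. Then
\begin{equation}\label{lim}
\lim_{n\to\infty}\frac1n\inf_Q\cF_n(Q)=\varphi_{s,d}(T)-\frac1d\int\log\rho\,d\mu ,
\end{equation}
where the finite constant $\varphi_{s,d}(T)$, defined in (\ref{phi}), does not depend on $M$, $D$ or $\rho$.
\end{proposition}

The a priori bound is a variant of the commutator estimates of \cite{LS18,HRS}. Fix an open ball
$\mathcal B\subset\R^D$ containing $M$.

\begin{lemma}\label{l:1}
Let $s=0$. There is $C_0$ such that $\widetilde W:=W+C_0n\ge n$ and the following holds. If $K$ is smooth
off the diagonal of $\mathcal B\times\mathcal B$ and
\begin{equation}\label{symb}
|\partial^\gamma K(x,y)|\le A\,|x-y|^{-|\gamma|},\qquad |\gamma|\le4D,
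\end{equation}
then
\[
\Big|\iint_{x\ne y}K(x,y)\,\nu(dx)\nu(dy)\Big|\le CA\,\widetilde W .
\]
In particular, $\nu(h)^2\le C_h\widetilde W$ for every $h\in C^\infty(M)$.
\end{lemma}

In the rest of this section $s=0$ and $T=2/\beta$.

\medskip

\textbf{Proof of Theorem \ref{t:1}.} Since $\iint_{x\ne y}\nu(dx)\nu(dy)=-n$, equation (\ref{EL}) gives
\begin{equation}\label{split}
\sum_{i\ne j}g_0(x_i-x_j)+n\sum_iV(x_i)=n^2\mathcal E_V-\frac nd\log n+W .
\end{equation}
For real $h\in C^\infty(M)$ introduce the perturbed ensemble
\[
P_h=Z_h^{-1}e^{-\beta W/2+\nu(h)}\mu^{\otimes n},
\]
with expectation $\E_h$. By (\ref{split}), the distribution (\ref{p}) is $P_h$ with $h=-\log\rho$.

We first obtain a rough bound. By the Gibbs variational principle,
\begin{equation}\label{Gibbs}
-T\log Z_h=\inf_Q\big\{\cF_n(Q)-T\,\E_Q\nu(h)\big\},
\end{equation}
and the infimum is attained at $P_h$. Lemma \ref{l:1} gives
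$|\E_Q\nu(h)|\le C(\cF_n(Q)+C_0n)^{1/2}$, and $\cF_n(P_0)=\inf\cF_n=O(n)$ by Proposition \ref{p:1}. Taking
$Q=P_0$ in (\ref{Gibbs}), we find
\[
\cF_n(P_h)-C\big(\cF_n(P_h)+C_0n\big)^{1/2}\le\inf\cF_n+Cn^{1/2}.
\]
This is a quadratic inequality for $(\cF_n(P_h)+C_0n)^{1/2}$. It yields, for fixed smooth $h$ and $u$,
\begin{equation}\label{rough}
\cF_n(P_h)\le\inf\cF_n+Cn^{1/2},\qquad |\E_h\nu(u)|\le Cn^{1/2}.
\end{equation}

Next we derive the loop equation. Put $k=\cD f/\rho$, so that $\int k\,d\mu=0$. Since $M$ is connected, the
equation $\dv(\rho\nabla u)=-\rho k$ has a smooth solution. Let $v=\nabla u$, and extend $v$ to a smooth
compactly supported vector field on $\R^D$. Then
\begin{equation}\label{v}
\int v\cdot\nabla\phi\,d\mu=\int\phi\,k\,d\mu
\end{equation}
for all $\phi\in W^{1,1}(M)$. As $d\ge2$, we may take $\phi=g_0(x-\cdot)$, and (\ref{D}) gives
\begin{equation}\label{vf}
\int v(y)\cdot\nabla_yg_0(x-y)\,\mu(dy)=f(x)+\mathrm{const}.
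\end{equation}
Define
\[
A_v=-\iint_{x\ne y}\frac{(v(x)-v(y))\cdot(x-y)}{|x-y|^2}\,\nu(dx)\nu(dy).
\]
This is the derivative of $W$ when both the particles and the background $n\mu$ move with velocity $v$. By
(\ref{vf}), moving only the background gives the derivative $-2n\nu(f)$. Hence
\[
\sum_iv(x_i)\cdot\nabla_{x_i}W=A_v+2n\nu(f).
\]
The density of $P_h$ belongs to $W^{1,1}(M^n)$, so we can integrate by parts along $v$ in each variable:
\[
\E_h\Big\{-\sum_ik(x_i)+\sum_iv\cdot\nabla h(x_i)-\frac\beta2\big(A_v+2n\nu(f)\big)\Big\}=0 .
\]
Using (\ref{v}) with $\phi=h$, we arrive at
\begin{equation}\label{loop}
\E_h\nu(f)=\frac1\beta\int_Mh\,\cD f\,dx-\frac1{2n}\E_hA_v+\frac1{\beta n}\E_h\nu(v\cdot\nabla h-k).
\end{equation}

By (\ref{rough}), the last term is $O(n^{-1/2})$. By Lemma \ref{l:1} and (\ref{rough}), the second term is
$O(1)$. Thus the loop equation already improves the bound $Cn^{1/2}$ to $C$ in every perturbed ensemble.
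The limit of the second term is given by the next lemma, whose proof follows the proof of the theorem.

\begin{lemma}\label{l:2}
If $\cF_n(Q_n)\le\inf\cF_n+o(n)$, then for every smooth tangent vector field $v$
\[
\lim_{n\to\infty}\frac1n\E_{Q_n}A_v=\frac1d\int\dv v\,d\mu .
\]
\end{lemma}

By (\ref{rough}) the lemma applies to $Q_n=P_h$. Integration by parts and (\ref{v}) give
\[
\int\dv v\,d\mu=-\int v\cdot\nabla\log\rho\,d\mu=-\int_M\cD f\,\log\rho\,dx .
\]
Therefore
\begin{equation}\label{mean}
\lim_{n\to\infty}\E_h\nu(f)=\int_M\Big(\frac h\beta+\frac{\log\rho}{2d}\Big)\cD f\,dx .
\end{equation}
Now take $h_\tau=\tau f-\log\rho$. Then
\[
\log\E_\beta\{e^{t\nu(f)}\}=\int_0^t\E_{h_\tau}\nu(f)\,d\tau .
\]
The integrand is nondecreasing in $\tau$, because its derivative is a variance. By (\ref{mean}) at the two
endpoints, it is bounded uniformly in $n$ and $\tau$. Dominated convergence and (\ref{mean}) give
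(\ref{t1}). $\square$

\medskip

\textbf{Proof of Lemma \ref{l:2}.} For small $|t|$ the map $\Phi_t(x)=x+tv(x)$ is a diffeomorphism of
$\R^D$. The manifold $M_t=\Phi_t(M)$ satisfies C1. The image of $\mu$ has density $\rho(x)/J_t(x)$ at the
point $\Phi_t(x)$, where $J_t=1+t\,\dv v+O(t^2)$ is the Jacobian of $\Phi_t|_M$. The energy (\ref{W}) of the
image configuration with the image background is
\[
W_t=W+\iint_{x\ne y}K_t(x,y)\,\nu(dx)\nu(dy),\qquad K_t(x,y)=-\log\frac{|\Phi_t(x)-\Phi_t(y)|}{|x-y|}.
\]
Write $v(x)-v(y)=B(x,y)(x-y)$ with a smooth matrix $B$. Then $K_t$ is a smooth function of $t$, $x$, $y$
and $(x-y)/|x-y|$. Hence $\partial_tK_t$ and $\partial_t^2K_t$ satisfy (\ref{symb}) uniformly in small $t$.
By Taylor's formula and Lemma \ref{l:1},
\[
|W_t-W-tA_v|\le Ct^2\,\widetilde W .
\]
We have $\E_{Q_n}\widetilde W\le Cn$, and $\Phi_t$ does not change the relative entropy. Applying
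Proposition \ref{p:1} to $M_t$, for fixed $t$, we obtain
\[
\cF_n(Q_n)+t\,\E_{Q_n}A_v+Ct^2n\ge n\Big(\varphi_{0,d}(T)-\frac1d\int\log\frac{\rho}{J_t}\,d\mu\Big)-o(n).
\]
By the hypothesis and Proposition \ref{p:1} for $M$, it follows that
\[
\liminf_{n\to\infty}\frac tn\,\E_{Q_n}A_v\ge\frac td\int\dv v\,d\mu-Ct^2 .
\]
It remains to divide by $|t|$ and let $t\to0$ from both sides. $\square$

\medskip

\textbf{Proof of Theorem \ref{t:2}.} By (\ref{split}),
\[
\log Q_{n,\beta}=-\frac\beta2\mathcal E_Vn^2+\frac\beta{2d}n\log n-n\int\log\rho\,d\mu+\log Z_{-\log\rho}.
\]
Integrating the second bound of (\ref{rough}) along the segment $h=-\tau\log\rho$, $0\le\tau\le1$ (the
integrand is again monotone), we get $\log Z_{-\log\rho}=\log Z_0+O(n^{1/2})$. Since
$\log Z_0=-\frac\beta2\inf\cF_n$, Proposition \ref{p:1} gives (\ref{t2}) with
$c_d(\beta)=-\frac\beta2\varphi_{0,d}(2/\beta)$. $\square$

\section{The constants and the minimal energy on spheres}\label{s:3}

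We decompose $g_s$ into Gaussians. Put
\[
\begin{array}{lll}
\theta(dr)=r^{-1}dr,&\omega(r)=1-e^{-1/r^2},&\hbox{if }s=0,\\[2pt]
\theta(dr)=2\,\Gamma(s/2)^{-1}r^{-s-1}dr,\quad&\omega(r)=1,&\hbox{if }s>0.
\end{array}
\]
Then
\begin{equation}\label{dec}
g_s(z)=\int_0^\infty\big(e^{-|z|^2/r^2}-1+\omega(r)\big)\,\theta(dr),\qquad
\int_0^1r^d\,\theta(dr)+\int_1^\infty\omega\,d\theta<\infty .
\end{equation}
For a finite signed measure $\tau$ on $\R^N$, with $\hat\tau(q)=\int e^{-iq\cdot x}\tau(dx)$, define
\begin{align}
\cG_r(\tau)&=\iint e^{-|x-y|^2/r^2}\tau(dx)\tau(dy)\notag\\
&=\Big(\frac2{\sqrt\pi\,r}\Big)^N\int\Big(\int e^{-2|z-y|^2/r^2}\tau(dy)\Big)^2dz
=\int\gamma_r(q)\,|\hat\tau(q)|^2dq ,\label{G}
\end{align}
where $\gamma_r(q)=(r/2\sqrt\pi)^Ne^{-r^2|q|^2/4}$. In particular $\cG_r\ge0$. From (\ref{dec}) we get
\begin{equation}\label{Wdec}
W=\int_0^\infty\big(\cG_{ra}(\nu)-n\,\omega(r)\big)\,\theta(dr).
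\end{equation}

Let $P$ be the law of a stationary point process $Y=\sum\delta_{y_i}$ in $\R^d$, with multiple points
allowed. The analogue of $\cG_r$ per unit volume is
\begin{equation}\label{er}
e_r(P)=\Big(\frac2{\sqrt\pi\,r}\Big)^d\,\E_P\Big(\int e^{-2|y|^2/r^2}\big(Y(dy)-dy\big)\Big)^2 .
\end{equation}
Denote by $\cP$ the set of such laws with intensity one and locally finite second moments. Every $P\in\cP$
has a spectral measure $S\ge0$ (see \cite[Ch.~8]{DV}), characterized by
\begin{equation}\label{S}
\E_P\Big|\int u(y)\big(Y(dy)-dy\big)\Big|^2=\int|\hat u(\xi)|^2S(d\xi).
\end{equation}
The identity holds for Schwartz functions and, by mollification, for piecewise continuous functions with
compact support. Expanding the square in (\ref{er}), or using (\ref{S}), we obtain
\begin{equation}\label{er2}
e_r(P)=1+b_r(P)-\pi^{d/2}r^d=(2\pi)^d\int\gamma_r\,dS,
\end{equation}
where
\[
b_r(P)=\E_P\sum_{i:\,y_i\in[0,1]^d}\ \sum_{j\ne i}e^{-|y_i-y_j|^2/r^2}.
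\]
The energy of $P\in\cP$ is
\[
\cW(P)=\int_0^\infty\big(e_r(P)-\omega(r)\big)\,\theta(dr).
\]
The integrand is at least $-\pi^{d/2}r^d$ for $r\le1$ and at least $-\omega(r)$ for $r\ge1$. So $\cW$ is
well defined, affine in $P$, and bounded from below.

Let $\Pi(\lambda)$ be the law of the Poisson process with mean measure $\lambda$. Inside a relative entropy
we denote a random configuration and its law by the same letter. By a \emph{window} we mean a finite union
of disjoint open balls in $\R^d$. With $Y_B$ the restriction of $Y$ to $B$, put
\[
\ent(P)=\sup_{B\ \mathrm{window}}\frac1{|B|}\,H\big(Y_B\,|\,\Pi(\mathbf 1_B\,dy)\big).
\]
The constant in Proposition \ref{p:1} is
\begin{equation}\label{phi}
\varphi_{s,d}(T)=\inf_{P\in\cP}\big\{\cW(P)+T\,\ent(P)\big\}.
\end{equation}

\medskip

\textbf{Proof of Theorem \ref{t:3}.} For $T=0$ we have $\inf\cF_n=\min W$. The potential of the uniform
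measure on a sphere is constant. For $s=0$ the first expansion therefore follows from (\ref{split}) and
Proposition \ref{p:1} with $\rho=|\Sp^d|^{-1}$. For $s>0$ dilate the sphere to unit volume, so that
$\rho\equiv1$. There the pair energy is $n^2$ times the energy of $\mu$, plus $n^{s/d}W$. Returning to
$\Sp^d$ multiplies energies by $|\Sp^d|^{-s/d}$. This proves the second expansion. In both cases
$w_{s,d}=\inf_{\cP}\cW$.

Let now $d=8$ or $24$. As in \cite{PS20}, we use the universal optimality theorem of Cohn, Kumar, Miller,
Radchenko and Viazovska \cite{CKMRV}. Let $B_R$ be the ball of radius $R$ centered at the origin. The theorem
implies that every discrete set $Y\subset\R^d$ with $\#(Y\cap B_R)/|B_R|\to1$ satisfies, for all $r>0$,
\begin{equation}\label{UO}
\liminf_{R\to\infty}\frac1{|B_R|}\sum_{y\ne y'\in Y\cap B_R}e^{-|y-y'|^2/r^2}
\ge\sum_{x\in\Lambda\setminus\{0\}}e^{-|x|^2/r^2}.
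\end{equation}
Take $P\in\cP$ with $\cW(P)<\infty$. Since $\int_0^1b_r(P)\,\theta(dr)<\infty$, the process has no multiple
points. Since $e_r(P)\ge\pi^{d/2}r^dS(\{0\})$, we have $S(\{0\})=0$. By (\ref{S}) and the ergodic theorem,
$Y$ then has density one almost surely. Taking expectations in (\ref{UO}) and using Fatou's lemma, we get
$b_r(P)\ge b_r(P_\Lambda)$, where $P_\Lambda$ is the law of the uniformly shifted lattice. Hence
$w_{s,d}=\cW(P_\Lambda)$.

It remains to compute this number. The function
$e_r(P_\Lambda)=\sum_{x\in\Lambda}e^{-|x|^2/r^2}-\pi^{d/2}r^d$ equals $1+O(r^d)$ at zero and, by Poisson
summation, decays exponentially at infinity. The usual continuation of the Epstein function is
\[
\zeta_\Lambda(z)=\frac2{\Gamma(z/2)}\int_0^\infty\big(e_r(P_\Lambda)-1\big)\,r^{-z-1}dr,\qquad0<\Re z<d .
\]
This gives $\cW(P_\Lambda)=\zeta_\Lambda(s)$ for $s>0$. Adding the integral of $e^{-1/r^2}$, we obtain
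\[
\zeta_\Lambda(z)+1=\frac2{\Gamma(z/2)}\int_0^\infty\big(e_r(P_\Lambda)-1+e^{-1/r^2}\big)\,r^{-z-1}dr ,
\]
which holds for $-2<\Re z<d$. As $2/\Gamma(z/2)=z+O(z^2)$, we conclude that
$\cW(P_\Lambda)=\zeta'_\Lambda(0)$ for $s=0$. $\square$

\section{Appendix: proof of Proposition \ref{p:1}}\label{s:4}

Put $b_r(X)=\sum_{i\ne j}e^{-|x_i-x_j|^2/(ra)^2}$. Since $n\int e^{-|x-y|^2/(ra)^2}\mu(dy)\le Cr^d$,
\begin{equation}\label{small}
\big|\cG_{ra}(\nu)-n-b_r(X)\big|\le Cnr^d .
\end{equation}
Together with (\ref{Wdec}) and (\ref{dec}) this gives
\begin{equation}\label{coerc}
0\le\int_1^\infty\cG_{ra}(\nu)\,\theta(dr)\le W+Cn .
\end{equation}
If $X$ has the symmetric law $Q$, then conditioning the Poisson process on its number of points gives
\begin{equation}\label{can}
H\big(X\,|\,\Pi(n\mu)\big)=H(Q\,|\,\mu^{\otimes n})+\log\frac{e^nn!}{n^n}.
\end{equation}
The last term is positive and is $O(\log n)$.

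\medskip

\textbf{The lower bound.} Suppose that $\cF_n(Q_n)\le Cn$ along a subsequence. By (\ref{coerc}) we may pass
to a further subsequence along which $n^{-1}\E W\to\overline W$ and, if $T>0$,
$n^{-1}H(X\,|\,\Pi(n\mu))\to\overline H$. We shall find $P\in\cP$ with
\begin{equation}\label{LB}
\overline W\ge\cW(P)-\frac1d\int\log\rho\,d\mu,\qquad\overline H\ge\ent(P).
\end{equation}
By (\ref{can}), this proves the lower bound in (\ref{lim}).

\emph{The local process.} Independently of $X$, choose a point $x$ with law $\mu$ and a uniformly
distributed linear isometry $O:\R^d\to T_xM$. Put
\[
c=\rho(x)^{1/d},\qquad\psi(y)=\exp_x(aOy/c),\qquad|y|\le n^{1/(2d)},
\]
and let $Y_n$ be the preimage of $X$ under $\psi$. The preimage of $n\mu$ has a density which tends to one,
uniformly in $(x,O)$ and locally uniformly in $y$. For every window $B$,
\begin{equation}\label{count}
\mathrm{Prob}\{z\in\psi(B)\}=n^{-1}\big(|B|+o(1)\big)\quad\hbox{uniformly in }z\in M.
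\end{equation}
Indeed, given $x$, this probability is the fraction of the sphere of radius
$c\,\mathrm{dist}(x,z)/a$ about the origin which lies in $B$, and we integrate it over $x$ in normal
coordinates at $z$. Thus $\E Y_n(B)\to|B|$. The pairs $(x,Y_n)$ are tight in the vague topology, and we may
assume that they converge in law to a pair $(x,Y)$. Let $P_x$ be the conditional law of $Y$ given $x$, and
let $P=\int P_x\,\mu(dx)$.

Fix $y_0\in\R^d$. Put $x'=\psi(y_0)$ and let $O'$ be the parallel transport of $O$ along the geodesic from
$x$ to $x'$. The map $(x,O)\mapsto(x',O')$ tends to the identity of the frame bundle in $C^1$, so it changes
the law of $(x,O)$ by $o(1)$ in total variation. The corresponding charts satisfy
$\psi^{-1}\circ\psi'(y)\to y+y_0$ locally uniformly. Hence the law of $(x,Y)$ is invariant under
translations of $Y$, and $P_x$ is stationary for almost every $x$.

\emph{The energy.} Fix $r>0$ and use the second expression in (\ref{G}) with $N=D$. Restrict the outer
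integral to the points $z=x+ra\,u$, where $x\in M$, $u\perp T_xM$ and $|u|\le L$. In this tube
$dz=(1+o(1))(ra)^{D-d}du\,dx$. Identify the normal spaces with $\R^{D-d}$ by measurable isometries. For
fixed $u$, the inner integral converges in law, jointly with $x$, to
\[
e^{-2|u|^2}\int e^{-2|y|^2/(rc)^2}\big(Y(dy)-dy\big).
\]
To see this, note that $|z-\psi(y)|^2/(ra)^2\to|u|^2+|y|^2/(rc)^2$ locally uniformly in $y$. Moreover,
integration over $x$ shows that the part of $X+n\mu$ at distance more than $L'a$ from $x$ contributes an
amount whose expectation tends to zero as $L'\to\infty$, uniformly in $n$. Now $dx=c^{-d}\mu(dx)$ and
$(2/\sqrt\pi)^{D-d}\int e^{-4|u|^2}du=1$. Fatou's lemma, followed by $L\to\infty$, gives
\begin{equation}\label{Fatou}
\liminf_{n\to\infty}\frac1n\,\E\,\cG_{ra}(\nu)\ge\int e_{rc}(P_x)\,\mu(dx).
\end{equation}

By (\ref{coerc}) and (\ref{Fatou}), $\int_1^\infty e_{rc}(P_x)\,\theta(dr)<\infty$ for almost every $x$. In
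particular $P_x$ has locally finite second moments. If its intensity is $\kappa$, Jensen's inequality gives
$e_r(P_x)\ge(\kappa-1)^2\pi^{d/2}r^d$. Since $s<d$, this forces $\kappa=1$. So $P_x\in\cP$.

By (\ref{small}), the functions $n^{-1}\E\,\cG_{ra}(\nu)-\omega(r)$ have a common $\theta$-integrable lower
bound. By (\ref{er2}), so do the functions $e_{rc}(P_x)-\omega(r)$. Thus (\ref{Wdec}), (\ref{Fatou}) and the
theorems of Fatou and Fubini give
\[
\overline W\ge\int\mu(dx)\int_0^\infty\big(e_{rc}(P_x)-\omega(r)\big)\,\theta(dr)
=\int\big(\cW(P_x)-\log c\big)\,\mu(dx).
\]
For $s>0$ the last equality holds because $c=1$. For $s=0$ it follows from
$\int_0^\infty(\omega(rc)-\omega(r))\,r^{-1}dr=-\log c$. We conclude that $\int e_r(P_x)\mu(dx)=e_r(P)$ is
finite for almost every $r$, so $P\in\cP$, and that the first inequality in (\ref{LB}) holds.

\emph{The entropy.} We use the argument of Shearer's lemma. Fix a window $B$ and a bounded continuous
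function $F$ of finitely many integrals $\int u\,dY$ with $u\in C_c(B)$. For fixed $n$, partition $M$ into
small sets $M_1,\dots,M_J$. Let $\delta_j\ge0$ be the mean relative entropy of $X_{M_j}$, conditioned on
$X_{M_1},\dots,X_{M_{j-1}}$, with respect to $\Pi(n\mu|_{M_j})$. The chain rule gives
$\sum_j\delta_j=H(X\,|\,\Pi(n\mu))$. By convexity, conditioning on fewer variables decreases the mean
relative entropy. Hence, for every union $A$ of sets of the partition,
\[
H\big(X_A\,|\,\Pi(n\mu|_A)\big)\le\sum_{j:\,M_j\subset A}\delta_j .
\]
Let $A$ be the union of those $M_j$ which lie in $\psi(B)$. If the partition is fine enough, then for every
$(x,O)$ the value $F(Y_n)$ depends only on $X_A$. The entropy inequality gives
\[
\E\{F(Y_n)\,|\,x,O\}\le\sum_{j:\,M_j\subset\psi(B)}\delta_j+\log\E_{\Pi(\mathbf 1_Bdy)}e^F+o(1).
\]
Averaging over $(x,O)$ and using (\ref{count}), we get
$\E_PF-\log\E_{\Pi(\mathbf 1_Bdy)}e^F\le|B|\,\overline H$. The supremum of the left side over $F$ is
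$H(Y_B\,|\,\Pi(\mathbf 1_Bdy))$. This completes the proof of (\ref{LB}).

\medskip

\textbf{The upper bound.} Let $Z=\sum_{i=1}^m\delta_{z_i}$ be a random configuration with a nonrandom number
$m$ of points, whose mean measure $\lambda=\E Z$ has bounded density. Define
\begin{align}
U_a(Z)&=\E\sum_{i\ne j}g_s\Big(\frac{z_i-z_j}a\Big)-\iint g_s\Big(\frac{x-y}a\Big)\lambda(dx)\lambda(dy)\notag\\
&=\int_0^\infty\big(\E\,\cG_{ra}(Z-\lambda)-m\,\omega(r)\big)\,\theta(dr),\label{U}
\end{align}
and let $\cC_a(Z)=U_a(Z)+T\,H(Z\,|\,\Pi(\lambda))$. Suppose that $X=\sum_lZ_l$, where the $Z_l$ are
independent and their mean measures add up exactly to $n\mu$. Then the cross terms in $\E W$ cancel, and
$\E W=\sum_lU_a(Z_l)$. A superposition of independent Poisson processes is Poisson, and applying a map does
not increase relative entropy. With (\ref{can}), this gives
\begin{equation}\label{add}
\inf\cF_n\le\sum_l\cC_a(Z_l).
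\end{equation}
We use two kinds of pieces, given by the following lemmas. The first is a simple form of the equal-measure
partitions of \cite{GL}. Both are proved at the end of the section.

\begin{lemma}\label{l:3}
Let $0<\varepsilon<1/4$ and let $n$ be large. Every measure of integer mass on $M$ with density at least
$\varepsilon n\rho/2$ and at most $n\rho$ is a sum of probability measures, each supported in a set of
diameter at most $C\varepsilon^{-1/d}a$.
\end{lemma}

\begin{lemma}\label{l:4}
Let $P\in\cP$ satisfy $\Phi:=\cW(P)+T\,\ent(P)<\infty$, and let $0<\varepsilon<1/4$. There are $R>0$ and a
random configuration $Z$ of exactly $m\ge(1-\varepsilon)R^d$ points in $(0,R)^d$, with mean density at most
$1+\varepsilon$, such that $\cC_1(Z)\le(\Phi+\varepsilon)\,m$.
\end{lemma}

A single point distributed according to one of the measures of Lemma \ref{l:3} has relative entropy $1$ in
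the definition of $\cC_a$. It has $U_a\le C\log(1/\varepsilon)$ if $s=0$ and $U_a\le0$ if $s>0$. Hence
\begin{equation}\label{single}
\cC_a\le C\log(1/\varepsilon)
\end{equation}
for such a piece. Applying Lemma \ref{l:3} to $n\mu$, we get $\inf\cF_n\le Cn$. By the lower bound,
$\varphi_{s,d}(T)$ is finite.

Fix $P$ and $\varepsilon$, and take $Z$ from Lemma \ref{l:4}. Below, the constants in $O(\varepsilon)$ do
not depend on $\varepsilon$ or $Z$. The bound on the mean density and (\ref{U}) give $U_1(Z)\ge-Cm$, so
$|U_1(Z)|\le Cm$.

Choose $\delta<\varepsilon$, small in terms of $Z$ and $\varepsilon$. By Vitali's covering theorem there are
finitely many disjoint open sets $\Omega_l\subset M$, of total measure $\sum\mu(\Omega_l)\ge1-\delta$, with
two properties. First, $\Omega_l$ is the image of a cube of $\R^d$ under a smooth map which multiplies
distances by factors in $[1-\delta,1+\delta]$. Second, $|\rho/\rho_l-1|\le\delta$ on $\Omega_l$ for a
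constant $\rho_l$. When $s>0$ we take $\rho_l=1$. Put
\[
a_l=(1+2\varepsilon)^{1/d}(n\rho_l)^{-1/d}.
\]
Fill the $l$-th cube, up to a set of volume $o(1)$, with disjoint cubes of side $Ra_l$. In each of them place
an independent copy of $Z$ dilated by $a_l$, and map these copies to $M$.

The resulting mean density is at most $(1-\varepsilon/2)n\rho$, and $\Omega_l$ receives
$(1+O(\varepsilon))\,n\mu(\Omega_l)$ points. Dilation by $a_l$ turns $U_1(Z)$ into
\[
U_a=U_1(Z)+m\log(a_l/a)\quad(s=0),\qquad U_a=(a/a_l)^s\,U_1(Z)\quad(s>0).
\]
By the first line of (\ref{U}), the map to $M$ changes this by at most $C_Z\delta$, where $C_Z$ depends only
on $Z$. The entropy is unchanged. So, for $\delta$ small enough, each copy in $\Omega_l$ has
\[
\cC_a\le m\Big(\Phi-\frac1d\log\rho_l+O(\varepsilon)\Big).
\]
The difference between $n\mu$ and the total mean measure of the copies has integer mass
$O(\varepsilon)n$ and satisfies the hypothesis of Lemma \ref{l:3}. We realize it by independent single
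points. From (\ref{add}) and (\ref{single}),
\[
\limsup_{n\to\infty}\frac1n\inf\cF_n\le\Phi-\frac1d\int\log\rho\,d\mu+C\varepsilon\log(1/\varepsilon).
\]
Letting $\varepsilon\to0$ and minimizing over $P$ proves Proposition \ref{p:1}. $\square$

\medskip

\textbf{Proof of Lemma \ref{l:3}.} Take a maximal $\ell$-separated set in $M$, where
$\ell=K\varepsilon^{-1/d}a$ and $K$ is a large constant. Each Voronoi cell has diameter at most $2\ell$ and
contains a geodesic ball of radius $\ell/2$, so its mass is at least $K^d/C$. Join two centers if their
distance is at most $3\ell$. The graph is connected and has degrees bounded independently of $K$. A walk
around a spanning tree visits each center at least once and at most $C$ times. Divide the measure of each
cell equally among its visits. For large $K$ every share has mass at least one. Arrange the shares in the
order of the walk, and cut at the integer values of the accumulated mass. Each piece is then a combination of
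at most two consecutive shares. $\square$

\medskip

\textbf{Proof of Lemma \ref{l:4}.} Choose a window $\Omega\subset(0,1)^d$ with $|\Omega|\ge1-\varepsilon$.
Put $B=R\Omega$, $\chi=\mathbf 1_B$ and $u=\chi/|B|$. We let $R\to\infty$; constants may now depend on $P$
and $\Omega$. The decay of the Fourier transform of a ball gives
\begin{equation}\label{ball}
|\hat\chi(\xi)|^2+R^{-2}|\nabla\hat\chi(\xi)|^2\le C|B|\,F(\xi),\qquad F(\xi):=R^d(1+R|\xi|)^{-d-1}.
\end{equation}

Let $w(q)=\int_1^\infty\gamma_r(q)\,\theta(dr)$, with $N=d$ in $\gamma_r$. This function is comparable to
$|q|^{s-d}$ for $|q|\le1$ and is at most $Ce^{-|q|^2/8}$ for $|q|\ge1$. By (\ref{er2}),
\begin{equation}\label{wS}
(2\pi)^d\int w\,dS=\int_1^\infty e_r(P)\,\theta(dr)<\infty .
\end{equation}
Applying (\ref{S}) to a fixed bump function multiplied by $e^{i\xi\cdot y}$ shows that the $S$-measure of
unit balls is uniformly bounded. Together with (\ref{wS}), this implies that
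\[
\Theta_R(\xi):=\min(1,|\xi|)^s\,|\xi|^{-d}\,(1+R|\xi|)^{-1/2}
\]
is $S$-integrable for $R=1$, and that $S(\{0\})=0$. Note that $\Theta_R\le\Theta_1$, that $\Theta_R\to0$
off the origin, and that
\begin{equation}\label{Theta}
\big(R^{-s}+\min(1,|\xi|)^s\log(2+R|\xi|)\big)F(\xi)\le C\,\Theta_R(\xi).
\end{equation}

\emph{Construction.} Put $\alpha=R^{-(d-s)/4}$ and $m=\lceil(1+\alpha)|B|\rceil$. Let $Y$ have law $P$ and
let $N_B=Y(B)$. By (\ref{S}), (\ref{ball}) and (\ref{Theta}),
\[
\E(N_B-|B|)^2\le CR^{d+s}\le C\alpha^4|B|^2 .
\]
Hence
\begin{equation}\label{Cheb}
\mathrm{Prob}\{N_B>m\}\le C\alpha^2,\qquad\E\{N_B\mathbf 1_{N_B>m}\}\le C\alpha^2|B| .
\end{equation}
Let $Z_1=Y_B$ if $N_B\le m$, and let $Z_1$ be empty otherwise. Let $Z_2$ consist of $L=m-Z_1(B)$
independent uniform points of $B$, and put $Z=Z_1+Z_2$. By (\ref{Cheb}), $\E L\le C\alpha|B|$. The mean
density $\rho_1$ of $Z_1$ satisfies $\rho_1\le\chi$ and $\int(\chi-\rho_1)=o(|B|)$. The mean measure
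$\lambda$ of $Z$ therefore has density at most $1+C\alpha$. Since $m=(1+o(1))|B|$, it remains to prove
\begin{equation}\label{goal}
U_1(Z)\le|B|\,\cW(P)+o(|B|),\qquad H(Z\,|\,\Pi(\lambda))\le|B|\,\ent(P)+o(|B|).
\end{equation}

\emph{Scales $r\le1$.} We have
\[
\E\,\cG_r(Z-\lambda)-m=\E\sum_{i\ne j}e^{-|z_i-z_j|^2/r^2}-\cG_r(\lambda).
\]
Pairs of points of $Z_1$ contribute at most $|B|\,b_r(P)$. The pairs containing a point of $Z_2$ contribute
at most $2m\,\E L\,\pi^{d/2}r^d/|B|=o(|B|)\,r^d$. Also
\[
\cG_r(\lambda)\ge\cG_r(\rho_1)\ge\cG_r(\chi)-o(|B|)\,r^d\ge\pi^{d/2}r^d\,|B|\,(1-o(1)).
\]
All these estimates are uniform in $r\le1$. By (\ref{er2}) and (\ref{dec}),
\begin{equation}\label{short}
\int_0^1\big(\E\,\cG_r(Z-\lambda)-m\omega\big)\,d\theta\le|B|\int_0^1\big(e_r(P)-\omega\big)\,d\theta+o(|B|).
\end{equation}

\emph{Scales $r\ge1$.} Since $\cG_r$ is a nonnegative quadratic form and $\lambda=\E Z$, we have
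$\E\,\cG_r(Z-\lambda)\le\E\,\cG_r(Z-mu)$. Write
\[
Z-mu=\mathbf 1_{N_B\le m}\,\tau+(Z_2-Lu),\qquad\tau=Y_B-N_Bu .
\]
The last summand has conditional mean zero given $Y$. Thus, by (\ref{G}),
\begin{equation}\label{long}
\int_1^\infty\E\,\cG_r(Z-\lambda)\,\theta(dr)\le\E\int w\,|\hat\tau|^2dq+\E L\int w\,(1-|\hat u|^2)\,dq .
\end{equation}
As $1-|\hat u(q)|^2\le C\min(1,R^2|q|^2)$, the second term is at most $C\alpha|B|\log R=o(|B|)$. For the
first term, observe that
$\hat\tau(q)=\int\chi(y)(e^{-iq\cdot y}-\hat u(q))(Y(dy)-dy)$. By (\ref{S}),
\[
\frac1{|B|}\E\int w\,|\hat\tau|^2dq=\int\Psi_R\,dS,\qquad
\Psi_R(\xi)=\frac1{|B|}\int w(q)\,\big|\hat\chi(\xi+q)-\hat u(q)\hat\chi(\xi)\big|^2dq .
\]
We estimate four contributions to $\Psi_R(\xi)$, $\xi\ne0$, using (\ref{ball}).
\begin{enumerate}
\item For $|q|\le1/R$ the squared modulus is at most $CR^2|q|^2|B|F(\xi)$. This region contributes at most
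$CR^{-s}F(\xi)$.
\item For $|q|>1/R$ the term $\hat u(q)\hat\chi(\xi)$, taken alone, contributes at most
\[
CF(\xi)\int_{|q|>1/R}|q|^{s-d}(R|q|)^{-d-1}dq\le CR^{-s}F(\xi).
\]
\item For $1/R<|q|<|\xi|/2$ the term $\hat\chi(\xi+q)$, taken alone, contributes at most
\[
CF(\xi)\int_{1/R<|q|<|\xi|/2}w\,dq\le CF(\xi)\min(1,|\xi|)^s\log(2+R|\xi|).
\]
\item For $|q|\ge\max(1/R,|\xi|/2)$ the same term contributes at most
$(2\pi)^d\sup_{|q|\ge|\xi|/2}w\le C\Theta_1(\xi)$. This contribution tends to $(2\pi)^dw(\xi)$, because
$(2\pi)^{-d}|\hat\chi|^2/|B|$ is an approximate identity.
\end{enumerate}
By (\ref{Theta}), the first three contributions are at most $C\Theta_R(\xi)$. The triangle inequality in
$L^2(w\,dq)$ now shows that $\Psi_R\le C\Theta_1$ and that $\Psi_R\to(2\pi)^dw$ off the origin. By dominated
convergence and (\ref{wS}), the right side of (\ref{long}) equals
$|B|\int_1^\infty e_r(P)\,\theta(dr)+o(|B|)$. Together with (\ref{short}) and (\ref{U}), this proves the
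first inequality in (\ref{goal}).

\emph{Entropy.} Among Poisson reference measures, the one with mean $\lambda=\E Z$ minimizes the relative
entropy of $Z$. Compare the pair $(Z_1,Z_2)$ with $\Pi(\chi\,dy)\otimes\Pi(\alpha\chi\,dy)$. Since $L$ is a
function of $Z_1$, the chain rule gives
\[
H(Z\,|\,\Pi(\lambda))\le H\big(Z_1\,|\,\Pi(\chi\,dy)\big)+\E\log\frac{e^{\alpha|B|}L!}{(\alpha|B|)^L}.
\]
As $L\le m\le2|B|$, the last term is at most $\alpha|B|+\E L\,\log(2/\alpha)=o(|B|)$.

Put $p=\mathrm{Prob}\{N_B\le m\}$. The law of $Z_1$ is a mixture, with weights $p$ and $1-p$, of the law of
$Y_B$ conditioned on $N_B\le m$ and of the empty configuration. The relative entropy of the former is at
most $p^{-1}\big(H(Y_B\,|\,\Pi(\chi\,dy))+\log2\big)$, and that of the latter equals $|B|$. By convexity and
(\ref{Cheb}),
\[
H\big(Z_1\,|\,\Pi(\chi\,dy)\big)\le|B|\,\ent(P)+\log2+C\alpha^2|B| .
\]
This proves the second inequality in (\ref{goal}). $\square$

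\section{Appendix: proof of Lemma \ref{l:1}}\label{s:5}

Here $s=0$. By (\ref{coerc}) we can choose $C_0$ so that $\widetilde W\ge n$ and
$\int_a^\infty\cG_r(\nu)\,r^{-1}dr\le\widetilde W$. The function $b_r(X)$ increases in $r$, so (\ref{small})
gives
\begin{equation}\label{b2}
b_2(X)\le C\int_2^3b_r(X)\,\frac{dr}r\le C\widetilde W,\qquad
\cG_r(\nu)\le C\widetilde W\quad(r\le2a).
\end{equation}

We may assume that $A=1$. After multiplying $K$ by fixed cutoff functions of $x$ and $y$ equal to one near
$M$, we may also assume that it has compact support in $\mathcal B\times\mathcal B$. A smooth dyadic
partition of unity in $|x-y|$ gives
\[
K=K_*+\sum_rK_r,\qquad r=2^ja,\quad j\ge1 .
\]
Here $K_*$ is bounded and supported in $|x-y|\le2a$. The kernel $K_r$ is supported in
$r/2\le|x-y|\le2r$ and satisfies $|\partial^\gamma K_r|\le Cr^{-|\gamma|}$ for $|\gamma|\le4D$. By
(\ref{b2}), the contribution of $K_*$ is at most $C(b_2(X)+n)\le C\widetilde W$.

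For $K_r$ put $u_r=(1-r^2\Delta)^{-D}\nu\in L^2(\R^D)$. Then
\[
\iint K_r\,d\nu\,d\nu=\iint\big[(1-r^2\Delta_x)^D(1-r^2\Delta_y)^DK_r\big]\,u_r(x)u_r(y)\,dx\,dy .
\]
The kernel in brackets is bounded and supported in $|x-y|\le2r$. By Schur's test the integral is at most
$Cr^D\|u_r\|_2^2$ in absolute value. The identity
\[
(1+r^2|q|^2)^{-2D}=\frac2{\Gamma(2D)}\int_0^\infty t^{4D}e^{-t^2(1+r^2|q|^2)}\,\frac{dt}t
\]
and (\ref{G}) show that
\[
r^D\|u_r\|_2^2=C\int_0^\infty t^{3D}e^{-t^2}\,\cG_{2tr}(\nu)\,\frac{dt}t .
\]
Summing over the dyadic values $r\ge2a$ and using (\ref{b2}), we obtain
\[
\sum_r\Big|\iint K_r\,d\nu\,d\nu\Big|\le C\int_0^\infty\min\big(1,(r/a)^{3D}\big)\,\cG_r(\nu)\,\frac{dr}r
\le C\widetilde W .
\]
This proves the first bound. For the second, extend $h$ smoothly to $\R^D$ and take $K(x,y)=h(x)h(y)$. The
omitted diagonal contributes $\sum_ih(x_i)^2\le Cn$. $\square$

\end{document}
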